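# Optimal approximate Carathéodory with one oracle call per vertex

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $u$ lie in the convex hull of a subset of the unit ball of $\ell_p^d$. We determine, up to a universal constant, how well $u$ can be approximated in $\ell_q$ by a convex combination of $k$ points of the set, for all $p,q\in[1,\infty]$ and all $k\le c_0d$. A deterministic algorithm attains this error with $k$ calls to a linear optimization oracle and $d\cdot k^{O(1)}$ further operations. For $p=q=\infty$ its error is $O(\sqrt{\log(ed/k)/k})$, which beats the mirror descent bound. For $(p,q)=(2,\infty)$ its error is $O(1/k)$. The method also removes all logarithmic factors from the recently established oracle complexity of Lipschitz convex optimization in mismatched norms.

## 1. Introduction

Let $B_p$ be the unit ball of $\ell_p^d$, let $X\subseteq B_p$ be finite, and let $u\in\operatorname{conv}X$. The approximate Carathéodory problem asks for a convex combination $\hat u$ of $k$ points of $X$ with $\|\hat u-u\|_q$ small. In the *oracle model*, the algorithm knows $u$ and accesses $X$ only through calls $y\mapsto\arg\min_{x\in X}\langle y,x\rangle$.

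All implied constants in $\lesssim$, $O(\cdot)$ and $\Theta(\cdot)$ are universal unless a subscript says otherwise. Running times count real arithmetic operations, including $\exp$ and $\log$. We write $z_+=\max\{z,0\}$ and $z_-=\max\{-z,0\}$, and $q'$ is the conjugate exponent of $q$.

### Previous results

**Oracle algorithms.** For $2\le p=q<\infty$, Maurey's sampling argument gives error $O(\sqrt{p/k})$ [1, 2]. Mirrokni, Paes Leme, Vladu and Wong [3] attain this bound deterministically with $k$ oracle calls, using mirror descent. They also prove that it is tight when $d$ is large enough. Greedy and Frank–Wolfe methods give such bounds too [4, 5, 6]. For $p=q=\infty$ the resulting error is $O(\sqrt{\log d/k})$. Klein and Young [7] proved a corresponding lower bound when $k$ is at most a small power of $d$.

**Discrepancy bounds.** For $2\le p\le q\le\infty$ and $k\le d$, Reis and Rothvoss [8] obtain an average of $k$ points with error

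$$
\lesssim\ \frac1{\frac12-\frac1p+\frac1q}\,\sqrt{\frac{\min\{p,\log(2d/k)\}}{k}}\;k^{1/q-1/p}.\tag{1}
$$

Their algorithm is randomized, and its input is an exact convex decomposition of $u$. Avoiding such a decomposition was the purpose of [3]. The first factor in (1) diverges at $(p,q)=(2,\infty)$. At that endpoint, the existence of an $O(1/k)$ approximation now follows from the Komlós conjecture, proved by Guo, Fang and Lu [9]. See also [10] for $\ell_p$-to-$\ell_q$ balancing with square matrices or with $p=2$.

**Mismatched norms.** The dual problem is to minimize a convex function over $B_{q'}$ when its subgradients lie in $B_p$. Answering a question of Guzmán [11], Bullins, Guzmán, Martínez-Rubio and Molina [12] obtained error $\widetilde O_{p,q}(k^{-1/2-1/p+1/q})$ with $k$ queries for $2\le p\le q$. Their method takes exponential time. Martínez-Rubio and Guzmán [13] gave a randomized polynomial-time method; see also [14]. Here $\widetilde O_{p,q}$ hides polylogarithmic factors in $d$ and $k$, and constants depending on $p,q$.

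### New results

**Theorem 1.** Let $2\le p<\infty$ and $k\ge1$. There is a deterministic algorithm that makes at most $k$ oracle calls, uses $d\cdot k^{O(1)}$ further operations, and returns a convex combination $\hat u$ of the oracle's answers such that

$$
\|\hat u-u\|_q\lesssim\sqrt{p/k}\;k^{1/q-1/p}\qquad\text{simultaneously for all }q\in[p,\infty].
$$

The case $q=p$ is the error bound of [3]. The other cases lead to the optimal dependence on all the parameters. For $p,q\in[1,\infty]$ and $1\le k\le d$, put

$$
L=\min\{p,\,q,\,k,\,\log(ed/k)\},\qquad
R=\sqrt L\;k^{-1+1/\min\{p,2\}}\,\max\{k^{1/q-1/p},\,d^{1/q-1/p}\}.
$$

**Theorem 2.** Let $p,q\in[1,\infty]$ and $1\le k\le d$. There is a universal constant $c_0>0$ for which the following hold.

* **(a)** A deterministic algorithm with at most $k$ oracle calls and $d\cdot k^{O(1)}$ further operations returns a convex combination $\hat u$ of the answers with $\|\hat u-u\|_q\lesssim R$.
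* **(b)** There are $x_1,\dots,x_k\in X$, not necessarily distinct, with $\|\frac1k\sum_t x_t-u\|_q\lesssim R$.
* **(c)** If $k\le c_0d$, there is an instance in which every combination $\hat u$ of $k$ points of $X$, even with arbitrary real weights, has $\|\hat u-u\|_q\gtrsim R$.

So in the worst case, $k$ oracle calls are as good as full knowledge of $X$ and unlimited computation. Part (a) is the main result. It improves the known oracle bounds as follows; the last two rows refer to the dual problem of [12, 13].

| Setting | Previous error with $k$ calls | New error with $k$ calls |
|---|---|---|
| $2\le p=q\le\infty$ | $\sqrt{\min\{p,\log d\}/k}$ | $\sqrt{\min\{p,\log(ed/k)\}/k}$ |
| $2\le p<q\le\infty$ | $\widetilde O_{p,q}(k^{-1/2-1/p+1/q})$ | $\sqrt L\,k^{-1/2-1/p+1/q}$ |
| $p=2,\ q=\infty$ | $\widetilde O(1/k)$ | $1/k$ |

Part (b) removes the divergent factor from (1), using the signing criterion of [9]. The upper bounds for $q<2$ are classical and are included for completeness.

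**Theorem 3.** Let $p\in[1,\infty]$, $q\in[2,\infty]$ and $k\le c_0d$. Consider minimizing a convex function over $B_{q'}$, given an oracle that returns its value and a subgradient in $B_p$. The minimax error of deterministic methods making $k$ queries is $\Theta(R)$.

Over the $\ell_1$ ball, for example, the error is $\Theta(1/k)$ for $\ell_2$-Lipschitz functions. It is $\Theta(\min\{1,\sqrt{\log(ed/k)/k}\})$ for $\ell_1$-Lipschitz functions.

Our algorithm outputs unequal weights, and Theorem 2(b) is an existence statement. We have not optimized the constants or the power of $k$ in the running time.

**The method.** We add to a mirror descent regularizer a log-determinant term modeled on Vaidya's volumetric barrier [15]. A new answer that is nearly a short linear combination of recent answers can be given a large weight. Any other answer increases the determinant. The determinant uses coordinate weights that depend on the query point and, as in AdaGrad [16], on the squared entries seen so far. This makes its size independent of $d$ and keeps the potential convex. Restarting the determinant about $p$ times gives the sharp factor $\sqrt p$.

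## 2. A cutting-plane game

In this section $2\le p\le k$ and $r=p/(p-1)\in(1,2]$. Fix

$$
\kappa=10^{-3},\quad\theta=10^{-4},\quad\zeta=\frac{\theta^2}{100},\quad
n=\lceil k/p\rceil,\quad N=\frac{\theta^2k}{300\,p},\quad\eta=\frac{N^{1/p}}{\sqrt n}\le1.
$$

For $x\ge0$ let $\chi(x)=\max\{x^{2-r},x^2\}$, with $0^0=1$. This function is nondecreasing and satisfies

$$
\chi(\lambda x)\le\lambda^2\chi(x)\quad(\lambda\ge1),\qquad x^2/\chi(x)=\min\{x^r,1\}\quad(x>0).
$$

Let $\varphi$ be the even convex function with $\varphi(0)=\varphi'(0)=0$ and $\varphi''(x)=1/\chi(|x|)$ for $x\ne0$. Explicitly, $\varphi'(x)=(p-1)x^{r-1}$ on $[0,1]$ and $\varphi'(x)=p-1/x$ on $[1,\infty)$. Since $\varphi(1)=(p-1)^2/p\ge p/4$,

$$
\tfrac p4\,\psi(x)\le\varphi(x)\le p\,\psi(x),\qquad\text{where }\psi(x)=\min\{|x|^r,|x|\}.\tag{2}
$$

Our regularizer is $\omega(y)=\sum_i\varphi(y_i)$.

Let $K\subset\mathbb R^d$ be nonempty, compact and convex. In round $t=1,\dots,k$ of the game, the player chooses $y_t\in K$. An adversary then chooses $v_t$ with $\|v_t\|_p\le\eta$.

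**Proposition 4.** The player has a deterministic strategy ensuring that

$$
\min_{t\le k}\,\langle y^*-y_t,v_t\rangle<1\qquad\text{for every }y^*\in K\text{ with }\omega(y^*)\le pN.
$$

### 2.1 The strategy

For a scalar $m\ge0$ define

$$
b(m)=\min\{1,m\}^{(p-1)/2},\qquad h_m(x)=\chi\big(\max\{|x|,b(m)\}\big).
$$

If $b(m)<1$ then $\sqrt m=b(m)^{r-1}$. Hence

$$
b(m)\le x<1\quad\Longrightarrow\quad\sqrt m\le x^{r-1}\ \text{ and }\ m\chi(x)\le x^r.\tag{3}
$$

Define also

$$
g(z)=(1+z_+)^{-2},\qquad
\beta(z)=\begin{cases}-\log(1+z),&z\ge0,\\-z+z^2/2,&z\le0.\end{cases}
$$

Then $\beta''=g\le1$ and $\beta(z)\ge-z$.

Each completed round $s$ will receive a scale $a_s\in(0,\theta]$, and with it the affine function

$$
z_s(y)=a_s\langle y-y_s,v_s\rangle.
$$

For a set $S$ of completed rounds and $m\in\mathbb R^d_{\ge0}$, let $Z=Z(y)$ be the $d\times|S|$ matrix with entries

$$
Z_{is}=a_s\,v_{s,i}\sqrt{h_{m_i}(y_i)\,g(z_s(y))},
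$$

and put

$$
\mathcal V_{S,m}(y)=\log\det(I+ZZ^{\top}).
$$

By the Cauchy–Binet formula, this determinant is a multi-affine polynomial in the quantities $h_{m_i}(y_i)$ and $g(z_s(y))$. It has nonnegative coefficients and constant term $1$. In particular, $\mathcal V_{S,m}$ is nondecreasing in each $m_i$. Write

$$
m(S)_i=\sum_{s\in S}v_{s,i}^2,\qquad\mathcal V_S=\mathcal V_{S,m(S)}.
$$

Split the rounds into *phases* of $n$ consecutive rounds, the last possibly shorter. There are at most $\lceil p\rceil\le3p/2$ phases. After $t$ rounds, let $j$ be the number of completed phases. Let $S$ be the set of completed rounds in the unfinished phase, so that $S=\emptyset$ when a phase has just ended. The potential is

$$
F_t(y)=\Big(4+\frac{4j}p\Big)\omega(y)+jN+\sum_{s\le t}\Big[\kappa\beta(z_s(y))+2z_s(y)_-\Big]+\mathcal V_S(y).
$$

Put $\mu_t=\min_KF_t$.

**Round $t$.** Choose $y_t\in K$ with $F_{t-1}(y_t)\le\mu_{t-1}+\zeta$, and receive $v_t$. Let $S$ be the set of earlier rounds of the current phase, and let $m=m(S\cup\{t\})$. Define the *leverage* of $v_t$ at $y$ by

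$$
\ell_t(y)=\min_{\delta\in\mathbb R^S}\Bigg\{\sum_i h_{m_i}(y_i)\Big(v_t-\sum_{s\in S}\delta_sa_sv_s\Big)_i^2+\sum_{s\in S}\frac{\delta_s^2}{g(z_s(y))}\Bigg\}.\tag{4}
$$

Set $a_t=\theta/\sqrt{1+\ell_t(y_t)}$.

### 2.2 Size and convexity of the determinant

**Lemma 5.** If $|S|\le n$, then $\mathcal V_S\le\frac4p\,\omega+N$ on $\mathbb R^d$.

*Proof.* For scalars $m\ge0$ and $x$, we claim that

$$
\log(1+mh_m(x))\le\psi(x)+m^{p/2}.
$$

There are three cases.

* If $|x|\ge1$, the left side is at most $\log(1+x^2)+\log\max\{1,m\}\le|x|+m^{p/2}$.
* If $b(m)\le|x|<1$, then $mh_m(x)\le|x|^r$ by (3).
* If $|x|<b(m)$, then $mh_m(x)=m\min\{1,m\}^{(p-2)/2}\le m^{p/2}$.

Now take $m=m(S)$. Hadamard's inequality, the claim and (2) give

$$
\mathcal V_S(y)\le\sum_i\log\big(1+m_ih_{m_i}(y_i)\big)\le\frac4p\,\omega(y)+\sum_im_i^{p/2}.
$$

The triangle inequality in $\ell_{p/2}$ gives $\|m\|_{p/2}\le n\eta^2=N^{2/p}$. ∎

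**Lemma 6.** The function $G=3\omega+2\sum_{s\in S}(z_s)_-+\mathcal V_S$ is convex.

*Proof.* The function $G$ is continuous. It suffices to find, near each point $y$, a convex minorant of $G$ that equals $G$ at $y$. To see this, suppose that on some segment $G$ minus its chord had a positive maximum. At the last maximizer, a local supporting line would have slope zero. Nearby later points would then also be maximizers, a contradiction.

Fix $y$ and let $m=m(S)$. Coordinates with $m_i=0$ do not occur in $\mathcal V_S$, so we may assume that all $m_i>0$. By the polynomial description above, $\mathcal V_S$ is a log-sum-exp, hence convex, function of the variables $\log h_{m_i}(y_i)$ and $\log g(z_s(y))$. Let $\sigma_i$ and $\tau_s$ be its partial derivatives in these variables at $y$. They lie in $[0,1]$, and they are given by

$$
\sigma_i=\big(Z(I+Z^\top Z)^{-1}Z^\top\big)_{ii},\qquad\tau_s=\big(Z^\top Z(I+Z^\top Z)^{-1}\big)_{ss}.\tag{5}
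$$

In particular, $\sigma_i\le(ZZ^\top)_{ii}\le m_ih_{m_i}(y_i)$. The tangent inequality gives, for all $w$ and with equality at $w=y$,

$$
G(w)\ge\text{const}+\sum_i\Big[3\varphi(w_i)+\sigma_i\log h_{m_i}(w_i)\Big]+\sum_{s\in S}\Big[2z_s(w)_-+\tau_s\log g(z_s(w))\Big].
$$

The function $2z_-+\tau_s\log g(z)$ is convex, since its slope is $-2$ for $z<0$ and $-2\tau_s/(1+z)$ for $z>0$.

Consider the $i$th term of the first sum. If $|y_i|<b(m_i)$, then $h_{m_i}$ is constant near $y_i$, so the term is locally convex. Otherwise $y_i\ne0$, and (3) together with $\sigma_i\le1$ gives

$$
\sigma_i\le\min\{|y_i|^r,1\}=y_i^2\,\varphi''(y_i).\tag{6}
$$

For some $\alpha\in\{2-r,2\}$ we have $\log h_{m_i}(x)\ge\alpha\log|x|$, with equality at $x=y_i$. By (6), the second derivative of $3\varphi(x)+\sigma_i\alpha\log|x|$ at $y_i$ is at least $\varphi''(y_i)>0$. This second derivative is continuous near $y_i$, so we have the required local convex minorant. ∎

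### 2.3 Progress in one round

Fix a round $t$, with $S$ and $m$ as in (4). For $y\in K$ put

$$
\Delta=y-y_t,\qquad\rho_i=\max\{|y_{t,i}|,b(m_i)\},\qquad\Gamma_s=z_s(y)-z_s(y_t),\qquad\pi_s=1+z_s(y_t)_+.
$$

We measure the distance from $y_t$ to $y$ by

$$
D(y)=\sum_iD_i+\sum_{s\in S}E_s,\qquad
D_i=\frac{\Delta_i^2}{\chi(\rho_i+|\Delta_i|)},\qquad
E_s=\frac{\Gamma_s^2}{(\pi_s+|\Gamma_s|)^2},
$$

where $D_i=0$ if $\Delta_i=0$. The function $D$ is continuous and vanishes at $y_t$.

By Lemma 6, $F_{t-1}-\omega-\kappa\sum_{s\in S}\beta(z_s)$ is convex. Along the segment from $y_t$ to $y$, we have $\varphi''\ge1/\chi(\rho_i+|\Delta_i|)$ in coordinate $i$, and $\beta''(z_s)\ge(\pi_s+|\Gamma_s|)^{-2}$. Therefore

$$
F_{t-1}(y)+F_{t-1}(y_t)-2F_{t-1}\Big(\frac{y+y_t}2\Big)\ge\frac\kappa4D(y).
$$

By the choice of $y_t$, this implies

$$
F_{t-1}(y)\ge\mu_{t-1}-\zeta+\frac\kappa4D(y).\tag{7}
$$

**Lemma 7.** If $D=D(y)\le1/10$, then

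$$
|z_t(y)|\le5\theta\sqrt D\qquad\text{and}\qquad\ell_t(y_t)\le5\ell_t(y)+1.
$$

*Proof.* Write $h_i,g_s,\ell$ for the values of $h_{m_i},g(z_s),\ell_t$ at $y_t$. Write $\tilde h_i,\tilde g_s,\tilde\ell$ for their values at $y$. Thus $h_i=\chi(\rho_i)$ and $g_s=\pi_s^{-2}$.

Since $E_s<1/9$, we have $|\Gamma_s|\le\pi_s/2$. Hence

$$
\Gamma_s^2\le\tfrac94E_s/g_s,\qquad1/g_s\le4/\tilde g_s.\tag{8}
$$

Call a coordinate $i$ *tame* if $|\Delta_i|\le\rho_i/2$, and *wild* otherwise. For tame $i$, the growth bound on $\chi$ gives

$$
\Delta_i^2\le\tfrac94D_ih_i,\qquad h_i\le4\tilde h_i.\tag{9}
$$

For wild $i$, put $x=\rho_i+|\Delta_i|<3|\Delta_i|$. Then $1>9D_i\ge x^2/\chi(x)=\min\{x^r,1\}$. So $b(m_i)\le x<1$, and (3) gives

$$
|\Delta_i|\sqrt{m_i}\le9D_i,\qquad m_ih_i\le9D_i.\tag{10}
$$

Let $\delta$ attain the minimum in (4) at $y_t$, and let $e=v_t-\sum_s\delta_sa_sv_s$. Since $a_s,g_s\le1$, Cauchy–Schwarz gives

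$$
e_i^2\le m_i(1+\|\delta\|_2^2)\le m_i(1+\ell).
$$

We have $\langle\Delta,v_t\rangle=\sum_i\Delta_ie_i+\sum_s\delta_s\Gamma_s$. By (8), (9) and Cauchy–Schwarz, the tame coordinates and the sum over $s$ together contribute at most $\frac32\sqrt{D\ell}$ in absolute value. By (10), the wild coordinates contribute at most $9D\sqrt{1+\ell}\le3\sqrt{D(1+\ell)}$. Multiplying by $a_t=\theta/\sqrt{1+\ell}$ proves the first inequality.

Now let $\tilde\delta$ attain the minimum in (4) at $y$. Its residual likewise satisfies $\tilde e_i^2\le m_i(1+\tilde\ell)$. Use $\tilde\delta$ as a candidate in (4) at $y_t$. By (8)–(10),

$$
\ell\le4\tilde\ell+\sum_{i\text{ wild}}h_i\tilde e_i^2\le4\tilde\ell+9D(1+\tilde\ell)\le5\tilde\ell+1.\qquad∎
$$

**Lemma 8.** In every round, $\mu_t\ge\mu_{t-1}-\theta^2/25$. If $\ell_t(y_t)\ge3$, then $\mu_t\ge\mu_{t-1}+\theta^2/20$.

*Proof.* For any matrix $Z$ and vector $w$,

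$$
\frac{\det(I+ZZ^\top+ww^\top)}{\det(I+ZZ^\top)}=1+w^\top(I+ZZ^\top)^{-1}w=1+\min_\xi\big\{\|w-Z\xi\|_2^2+\|\xi\|_2^2\big\}.
$$

Consequently

$$
\mathcal V_{S\cup\{t\}}=\mathcal V_{S,m}+T\ge\mathcal V_S+T,\qquad\text{where }T(y)=\log\big(1+a_t^2\,g(z_t(y))\,\ell_t(y)\big)\ge0.
$$

If round $t$ ends a phase, the potential replaces $\mathcal V_{S\cup\{t\}}$ by $\frac4p\omega+N$. By Lemma 5 this can only increase it. Since $\beta(z)\ge-z$, in every round we have

$$
F_t\ge\Phi+T,\qquad\text{where }\Phi=F_{t-1}-\kappa z_t\text{ is convex}.
$$

Let $y\in K$, and suppose first that $D=D(y)\le1/10$. By (7) and Lemma 7,

$$
\Phi(y)\ge\mu_{t-1}-\zeta+\kappa\big(D/4-5\theta\sqrt D\big).\tag{11}
$$

The right side is at least $\mu_{t-1}-\zeta-25\kappa\theta^2=\mu_{t-1}-0.035\,\theta^2$. If also $\ell_t(y_t)\ge3$, then Lemma 7 gives $\ell_t(y)\ge(1+\ell_t(y_t))/10$ and $g(z_t(y))\ge0.99$. In that case

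$$
T(y)\ge\log(1+0.099\,\theta^2)\ge0.09\,\theta^2.
$$

So $F_t(y)$ satisfies both claimed lower bounds.

Suppose instead that $D(y)>1/10$. Choose $y^\circ$ on the segment from $y_t$ to $y$ with $D(y^\circ)=1/10$. By (11),

$$
\Phi(y^\circ)\ge\mu_{t-1}-\zeta+\kappa(1/40-2\theta)\ge\mu_{t-1}+\theta^2>\mu_{t-1}+\zeta\ge\Phi(y_t).
$$

By convexity, $F_t(y)\ge\Phi(y)\ge\Phi(y^\circ)\ge\mu_{t-1}+\theta^2$. ∎

### 2.4 Proof of Proposition 4

Suppose that $y^*\in K$ has $\omega(y^*)\le pN$ and $\langle y^*-y_t,v_t\rangle\ge1$ for all $t$. Then $z_t(y^*)\ge a_t>0$ in every round.

Let $k_0$ be the number of rounds with $\ell_t(y_t)<3$. In these rounds $a_t>\theta/2$, so

$$
\kappa\beta(z_t(y^*))\le-\kappa\log(1+\theta/2)\le-\theta^2.
$$

After round $k$ we have $S=\emptyset$ and $j\le3p/2$. Therefore

$$
\mu_k\le F_k(y^*)\le10pN+\tfrac32pN-k_0\theta^2\le\frac{k\theta^2}{25}-k_0\theta^2.
$$

On the other hand, $\mu_0\ge0$, so Lemma 8 gives

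$$
\mu_k\ge\frac{(k-k_0)\theta^2}{20}-\frac{k_0\theta^2}{25}\ge\frac{k\theta^2}{20}-k_0\theta^2.
$$

This is a contradiction. ∎

## 3. Proof of Theorem 1

If $k<p$, any point of $X$ will do. Its error is at most $2$, while $\sqrt{p/k}\,k^{-1/p}\ge k^{-1/k}\ge1/2$. So assume $p\le k$.

**The error.** For $q\ge p$ we have $1\le q'\le r$, and so $\psi(x)\le|x|^{q'}$. By (2),

$$
\omega\le pN\quad\text{on }N^{1/q'}B_{q'}.\tag{12}
$$

Since $n\le2k/p$ and $p^{1/p}\le2$, we also have

$$
\varepsilon_q:=\frac1{\eta N^{1/q'}}=\sqrt n\,N^{-1-1/p+1/q}\lesssim\sqrt{p/k}\;k^{1/q-1/p}.\tag{13}
$$

Play the game on $K=kB_r$. Let $x_t$ be the oracle's answer to $y_t$, and set $v_t=\eta(x_t-u)/2$. Then $\|v_t\|_p\le\eta$. Moreover $\langle y_t,v_t\rangle\le0$, because $u\in\operatorname{conv}X$.

Let $Y=\operatorname{conv}(NB_1\cup N^{1/r}B_r)\subseteq K$. By (12) and convexity, $\omega\le pN$ on $Y$. Proposition 4 therefore gives $\min_t\langle y,v_t\rangle<1$ for every $y\in Y$. By the minimax theorem, some probability vector $w\in\mathbb R^k$ satisfies

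$$
\max\Big\{N\Big\|\sum_tw_tv_t\Big\|_\infty,\ N^{1/r}\Big\|\sum_tw_tv_t\Big\|_p\Big\}\le1.\tag{14}
$$

The algorithm finds a probability vector $w$ for which the left side is at most $2$, and returns $\hat u=\sum_tw_tx_t$. Then $\|\hat u-u\|_q\le4\varepsilon_q$ for $q=p$ and for $q=\infty$. Interpolation gives the same bound for all $q$ in between.

**The running time.** Each $F_t$ is convex by Lemma 6. A subgradient of the local minorant built in that proof is a subgradient of $G$. So by (5), the value and a subgradient of $F_t$ can be computed in $O(dk^2+k^3)$ operations.

On $K$ these subgradients have $\ell_p$ norm $O(k^2)$, for the following reasons.

* Since $|\varphi'(x)|\le p|x|^{r-1}$, we have $\|\nabla\omega(y)\|_p\le p\|y\|_r^{r-1}\le k^2$.
* The term $\sigma_i\log h_{m_i}$ contributes $0$ to coordinate $i$ if $|y_i|<b(m_i)$. Otherwise it contributes at most $2\sigma_i/|y_i|\le2|y_i|^{r-1}$, by (6).
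* Since $\|v_s\|_p\le1$ and $|z_s|\le2k$ on $K$, each of the at most $k$ functions $z_s$ contributes $O(k)$.

Run mirror descent on $kB_r$ with the $(r-1)$-strongly convex mirror map $\frac12\|y\|_r^2$, as in [3]. For subgradients of $\ell_p$ norm at most $M$, it reaches additive error $\zeta$ in $O(pk^2M^2/\zeta^2)$ steps. Each step needs one subgradient and $O(d)$ further operations. Thus $y_t$ is found in $d\cdot k^{O(1)}$ operations, with no oracle calls.

Finally, the left side of (14) is convex in $w$ and $k$-Lipschitz in the $\ell_1$ norm. Projected subgradient descent minimizes it over the simplex to additive error $1$ in $k^{O(1)}$ steps, each of cost $d\cdot k^{O(1)}$. ∎

## 4. Proof of Theorem 2(a)

**Lemma 9.** Let $q\ge2$ and $k\le d$. At least one of the following holds.

1. $B_p\subseteq2R\,B_q$.
2. There are a finite $p_0\in[2,q]$ and $\Lambda\ge1$ such that $B_p\subseteq\Lambda B_{p_0}$ and $\Lambda\sqrt{p_0/k}\;k^{1/q-1/p_0}\lesssim R$.

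*Proof.* If $p\le2$, take $p_0=2$ and $\Lambda=1$. So let $p>2$.

Suppose $L=k$. If $q<p$, then $R=d^{1/q-1/p}$. If $q\ge p$, then $R\ge k^{-1/k}\ge1/2$. In both cases the first alternative holds.

Suppose $L<k$. Take $p_0=\max\{2,L\}\le\min\{p,q\}$ and $\Lambda=d^{1/p_0-1/p}$. Then

$$
\Lambda\sqrt{p_0/k}\;k^{1/q-1/p_0}=\sqrt{p_0/L}\;R\;(d/k)^{1/p_0-1/\min\{p,q\}}.
$$

Here $p_0\le2L$. The last factor equals $1$ if $p_0=\min\{p,q\}$. Otherwise $p_0\ge L=\log(ed/k)$, and the factor is at most $e$. ∎

Let $q\ge2$. Under the first alternative, return any point of $X$. Under the second, apply Theorem 1 to $X/\Lambda$ with exponent $p_0$.

If $q<2\le p$, use the result for $(p,2)$ and the inequality $\|\cdot\|_q\le d^{1/q-1/2}\|\cdot\|_2$.

If $p,q<2$, use the classical greedy method [4] in $\ell_s$, where $s=\max\{p,q\}$. The case $s=1$ is trivial. For $1<s<2$,

$$
|a+b|^s\le|a|^s+s|a|^{s-1}\operatorname{sgn}(a)\,b+2|b|^s.
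$$

Let $w$ be the sum of the vectors $x_t-u$ obtained so far, and query the gradient of $\|w\|_s^s$. Each answer increases $\|w\|_s^s$ by at most $2\cdot2^s$. The average of $k$ answers therefore has $\ell_s$ error $O(k^{1/s-1})$. Its $\ell_q$ error is $O(d^{1/q-1/s}k^{1/s-1})=O(R)$. ∎

## 5. Proof of Theorem 2(c)

**Lemma 10.** If $k\le c_0d$, there are $n\ge2k$ and $A\in\mathbb R^{d\times n}$, with columns in $B_p$, such that

$$
\|Ax\|_q\gtrsim R\,\|x\|_1\qquad\text{for all }x\in\mathbb R^n.
$$

*Proof.* We first build a matrix $A_0$ with $d_0\le d$ rows and columns in $B_p$. If $p\le q$, we obtain $A$ by padding with zero rows. If $q<p$, we stack $J=\lfloor d/d_0\rfloor$ copies of $J^{-1/p}A_0$ before padding. Stacking multiplies $\|A_0x\|_q$ by

$$
J^{1/q-1/p}\ge\tfrac12(d/d_0)^{1/q-1/p}.
$$

For $p\le2$, take $A_0=I_{2k}$. The inequality $\|x\|_q\ge(2k)^{1/q-1}\|x\|_1$ gives the claim.

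For $p>2$ we use a standard Kashin-type fact. There is an integer $C_1$ such that, for every $m$, some $U\in\{\pm1\}^{C_1m\times m}$ satisfies

$$
\frac{\|Ux\|_1}{C_1m}\ge\frac{\|x\|_2}3\qquad\text{for all }x\in\mathbb R^m.\tag{15}
$$

To see this, take $U$ uniformly at random. For a fixed unit vector $x$, the left side is an average of $C_1m$ independent $O(1)$-subgaussian variables with mean in $[1/\sqrt3,1]$. For large $C_1$, with positive probability it lies in $[1/2,1.1]$ throughout a $\frac1{10}$-net of the sphere of size at most $21^m$. On the whole sphere it is then at most $1.1/0.9$, and hence at least $1/2-0.11/0.9>1/3$.

Let $c_0=1/(6C_1)$, and put

$$
l=\Big\lfloor\min\Big\{p,\,q,\,k,\,\log_2\frac d{3C_1k}\Big\}\Big\rfloor,\qquad m=\lceil2k/l\rceil,\qquad n=lm,\qquad d_0=C_1m2^l.
$$

Then $l\ge1$, $l\gtrsim L$, $m\le3k/l$ and $d_0\le d$. Split $x\in\mathbb R^n$ into blocks $x^1,\dots,x^l\in\mathbb R^m$, and define

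$$
(A_0x)_{i,\sigma}=d_0^{-1/p}\sum_{j=1}^l\sigma_j(Ux^j)_i,\qquad1\le i\le C_1m,\quad\sigma\in\{\pm1\}^l.
$$

Every column of $A_0$ has $\ell_p$ norm $1$. For each $i$, keep only one row $(i,\sigma)$ in which all the summands are nonnegative. By (15), the average of these $C_1m$ entries is at least

$$
d_0^{-1/p}\sum_j\frac{\|x^j\|_2}3\ge d_0^{-1/p}\frac{\|x\|_1}{3\sqrt m}.
$$

Therefore

$$
\|A_0x\|_q\gtrsim2^{-l/p}(C_1m)^{1/q-1/p}\sqrt{L/k}\;\|x\|_1.
$$

If $p\le q$, the claim follows from $l\le p$ and $m\le3k$. If $q<p$, stacking gives

$$
\|Ax\|_q\gtrsim2^{-l/q}d^{1/q-1/p}\sqrt{L/k}\,\|x\|_1,
$$

and the claim follows from $l\le q$. ∎

Let $X$ be the set of columns of $A$, and let $u=A\mathbf1/n$. If $w\in\mathbb R^n$ has at most $k$ nonzero entries, then $\|w-\mathbf1/n\|_1\ge(n-k)/n\ge1/2$. Hence $\|Aw-u\|_q\gtrsim R$. ∎

## 6. Proof of Theorem 2(b)

The reductions in Section 4 preserve equal weights. So it suffices to find, for $2\le p\le q$ with $p$ finite, an average of $k$ points with $\ell_q$ error $O(\sqrt{p/k}\,k^{1/q-1/p})$. For $p\ge4$ this follows from (1), whose first factor is then at most $4$.

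For $2\le p\le4$ we use two known results.

**Reduction to vector balancing** [8, Theorem 2]. Suppose that any $n$ vectors in $B_p$ have a signed sum of $\ell_q$ norm at most $\mathrm{vb}_n$. Then some average of $k$ points of $X$ has $\ell_q$ error at most $4\sum_{j\ge1}\mathrm{vb}_{2^jk}/(2^jk)$.

**Signing criterion** [9, Corollary 2.3]. Let $\Omega$ be a bounded, open, symmetric convex set. Suppose it supports a probability density $\varrho\in W^{1,1}(\mathbb R^n)$ with $\int|\partial_w\varrho|\le\|w\|_2$ for all $w$. Then every finite family of vectors of Euclidean norm at most $1/3$ has a signed sum in $\Omega$.

We use the criterion through Fisher information, as in the work of Smirnov and Vershynin discussed in [9]. Let $\mathcal I=\int\nabla\varrho\,\nabla\varrho^\top/\varrho$. By Cauchy–Schwarz,

$$
\int|\partial_w\varrho|\le\sqrt{w^\top(\mathcal I+I)w}.
$$

The right side is a Euclidean norm. Change variables linearly and apply the criterion to small multiples of the coordinate vectors. This gives:

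$(*)$ If $\mathcal I_{jj}\lesssim1$ for all $j$, then $C\Omega$ contains a point of $\{\pm1\}^n$, for a universal constant $C$.

**Lemma 11.** Let $2\le p\le4$, and let $V\in\mathbb R^{d\times n}$ have columns in $B_p$. Then some $\epsilon\in\{\pm1\}^n$ satisfies $\|V\epsilon\|_\infty\lesssim n^{1/2-1/p}$ and $\|V\epsilon\|_p\lesssim\sqrt n$.

*Proof.* Discard zero rows. Put $\tau=n^{1/2-1/p}$, and let $\tau s_i$ be the Euclidean norm of row $i$. The triangle inequality in $\ell_{p/2}$ gives $\sum_is_i^p\le n^{p/2}/\tau^p=n$.

Let $f(t)=t^4/(1-t^2)$ on $(-1,1)$, and $f=\infty$ elsewhere. Let $\xi\in\mathbb R^n$ have the smooth density $\varrho_0\propto e^{-W}$, where

$$
W(\xi)=\tfrac12\|\xi\|_2^2+\sum_if(T_i),\qquad T_i=(V\xi)_i/\tau.
$$

By Prékopa's theorem, the density of $T_i$ is $e^{-f(t)-t^2/(2s_i^2)}$ times an even log-concave factor. Such a factor is nonincreasing in $|t|$. By Chebyshev's association inequality, removing it and renormalizing can only increase the expectation of an increasing function of $|t|$.

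The function $f''$ is even and increasing in $|t|$, and $f''(t)e^{-f(t)}\lesssim t^2$. Therefore

$$
\mathbb Ef''(T_i)\le\frac{\int_{-1}^1f''(t)\,e^{-f(t)-t^2/(2s_i^2)}\,dt}{\int_{-1}^1e^{-f(t)-t^2/(2s_i^2)}\,dt}\lesssim\min\{1,s_i\}^2\le s_i^{p-2}.
$$

Integration by parts and Hölder's inequality now give

$$
\mathbb E(\partial_jW)^2=\mathbb E\,\partial_j^2W\lesssim1+\tau^{-2}\sum_iV_{ij}^2s_i^{p-2}\le1+\tau^{-2}n^{1-2/p}=2.
$$

The same comparison, made directly with the Gaussian density, gives $\mathbb E|T_i|^p\lesssim s_i^p$ and $\mathbb E\xi_j^2\le1$. So for some $M\lesssim\sqrt n$, the norm

$$
\|\xi\|_*=\|\xi\|_2+\|V\xi\|_p
$$

is at most $M$ with probability at least $1/2$.

Let $\gamma(\xi)=\min\{1,(M+1-\|\xi\|_*)_+\}$ and $\varrho=\gamma^2\varrho_0/\mathbb E\gamma^2$. We have $|\partial_j\gamma|\le2$ almost everywhere, and $\mathbb E\gamma^2\ge1/2$. Hence the Fisher information of $\varrho$ satisfies

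$$
\mathcal I_{jj}\le2\,\mathbb E\,(2\partial_j\gamma-\gamma\,\partial_jW)^2\lesssim1.
$$

Apply $(*)$ with $\Omega=\{\xi:\|V\xi\|_\infty<\tau,\ \|\xi\|_*<M+1\}$. ∎

By interpolation, Lemma 11 gives $\mathrm{vb}_n\lesssim n^{1/2-1/p+1/q}$. The exponent is at most $1/2$, so the series in the reduction is $O(k^{-1/2-1/p+1/q})$. This proves Theorem 2(b). ∎

Applying (b) to the oracle's answers and the point $\hat u$ from (a) shows that the equal-weight approximation can be chosen among those answers. So it needs no further oracle calls.

## 7. Proof of Theorem 3

**Upper bound.** Under the first alternative of Lemma 9, every feasible point has error at most $4R$. Under the second, rescaling the objective $f$ reduces the claim to the bound $O(\sqrt{p/k}\,k^{1/q-1/p})$ for finite $p\in[2,q]$. As in Section 3, we may assume $p\le k$.

Play the game on $K=N^{1/q'}B_{q'}$. Query $f$ at $x_t=y_t/N^{1/q'}$, receive a subgradient $f'(x_t)\in B_p$, and set $v_t=-\eta f'(x_t)$. Let $x^*\in B_{q'}$ be arbitrary, and put $y^*=N^{1/q'}x^*$. By (12) and Proposition 4, some round $t$ satisfies

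$$
f(x_t)-f(x^*)\le\langle f'(x_t),x_t-x^*\rangle=\varepsilon_q\langle y^*-y_t,v_t\rangle<\varepsilon_q.
$$

Return the query with the smallest value of $f$, and use (13).

**Lower bound.** We apply the resisting oracle of Nemirovski and Yudin [17] to the matrix $A$ of Lemma 10. Count the output as query number $k+1$, and note that $k+1\le n$.

At query $x_t$, choose an unused column $A_j$ that maximizes $|\langle A_j,x_t\rangle|$. Let $c_t=\pm A_j$, with the sign chosen so that $\langle c_t,x_t\rangle\ge0$. Answer according to the function $f_t=\max_{s\le t}\langle c_s,\cdot\rangle$.

The final function $f=f_{k+1}$ satisfies $f\ge f_t$ and $f(x_t)=f_t(x_t)$, so every answer is valid for $f$. The output has $f(x_{k+1})\ge0$. By the minimax theorem and Lemma 10,

$$
-\min_{B_{q'}}f=\min_{w\ge0,\ \sum_tw_t=1}\Big\|\sum_tw_tc_t\Big\|_q\gtrsim R.\qquad∎
$$
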